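# Simultaneous Values of the Baire Category Characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which regular cardinals can simultaneously be the values of the bounding number, the dominating number, and the four characteristics of Baire category. The only restrictions are the classical ones, given by Borel morphisms and sequential composition. The unsettled case was $\mathrm{cov}(\mathcal M)<\mathrm{non}(\mathcal M)$. We settle it with a ccc forcing that also gives $\mathrm{non}(\mathcal N)$ and $\mathrm{cov}(\mathcal N)$ any regular values satisfying $\mathrm{cov}(\mathcal M)\le\mathrm{non}(\mathcal N)\le\mathrm{cov}(\mathcal N)\le\mathrm{non}(\mathcal M)$. The required reals are built in an extension that collapses cardinals, and we then show that they generate a ccc subextension.

## 1. Introduction

The cardinal characteristics associated with the ideal $\mathcal M$ of meager sets are tied to the bounding number $\mathfrak b$ and the dominating number $\mathfrak d$ by three inequalities and two equations:

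$$
\begin{gathered}
\mathfrak b\le\mathfrak d,\qquad \mathfrak b\le \mathrm{non}(\mathcal M),\qquad \mathrm{cov}(\mathcal M)\le\mathfrak d,\\
\mathrm{add}(\mathcal M)=\min\{\mathfrak b,\mathrm{cov}(\mathcal M)\},\qquad
\mathrm{cof}(\mathcal M)=\max\{\mathfrak d,\mathrm{non}(\mathcal M)\}.
\end{gathered}\tag{1}
$$

Blass [3] described these six cardinals as the norms of three Borel relations and their duals. He proposed that the content of a provable inequality should be a Borel morphism, and that of a provable minimum or maximum should involve a sequential composition. Everything in (1) has such an explanation [3, 12]. We are concerned with the converse question. Are these the only restrictions on the six cardinals?

If only the values $\aleph_1$ and $\aleph_2$ are allowed, the answer is yes, even after one includes the characteristics of the ideal $\mathcal N$ of null sets [2]. Two values, however, cannot rule out a restriction that applies only when three or more of the cardinals differ, or when all of them exceed $\aleph_1$.

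For larger values the problem splits into two cases. When $\mathrm{non}(\mathcal M)\le\mathrm{cov}(\mathcal M)$, finite support iteration is available, and the work on Cichoń's maximum [6, 7, 10] gives much more than we need.

When $\mathrm{cov}(\mathcal M)<\mathrm{non}(\mathcal M)$, the Cohen reals added at limit stages make that method unsuitable. Large measure algebras and creature products [5] give this inequality, but with $\mathrm{cov}(\mathcal M)=\aleph_1$. Brendle [4] invented shattered iterations to obtain

$$\aleph_1<\mathrm{cov}(\mathcal M)=\mathrm{non}(\mathcal N)<\mathrm{cov}(\mathcal N)=\mathrm{non}(\mathcal M).$$

That is the closest earlier result. It does not prescribe $\mathfrak b$ and $\mathfrak d$, and it does not separate the measure characteristics from the category characteristics. We shall do both, for arbitrary regular values. It follows that (1) is a complete list of restrictions on such values.

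Section 2 states the results. Section 3 describes the forcing, and Section 4 proves the countable chain condition. Sections 5 and 6 compute the characteristics of category and of measure. Section 7 explains why the method stops short of separating all of Cichoń's diagram.

## 2. Possible Values

The hypotheses of our theorem say only that the intended values respect Cichoń's diagram and that $\mathrm{non}(\mathcal N)\le\mathrm{cov}(\mathcal N)$.

**Theorem.** *Let $\kappa_1\le\kappa_2\le\kappa_3\le\kappa_4$ and $\theta_1\le\theta_2$ be uncountable regular cardinals with $\theta_1\le\kappa_4$ and $\kappa_1\le\theta_2$. Let $\mu=\mu^{\aleph_0}\ge\max\{\kappa_4,\theta_2\}$. Then some ccc forcing forces*

$$
\begin{gathered}
\mathrm{cov}(\mathcal M)=\kappa_1,\quad \mathrm{non}(\mathcal N)=\kappa_2,\quad \mathrm{cov}(\mathcal N)=\kappa_3,\quad \mathrm{non}(\mathcal M)=\kappa_4,\\
\mathfrak b=\theta_1,\quad \mathfrak d=\theta_2,\quad \mathrm{add}(\mathcal N)=\aleph_1,\quad \mathrm{cof}(\mathcal N)=\mathfrak c=\mu .
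\end{gathered}
$$

There are thirteen ways to order the six regular parameters strictly. Each gives a model with $\mathrm{cov}(\mathcal M)<\mathrm{non}(\mathcal M)$ and eight different values in Cichoń's diagram. One example is

$$\aleph_1<\mathfrak b<\mathrm{cov}(\mathcal M)<\mathfrak d<\mathrm{non}(\mathcal N)<\mathrm{cov}(\mathcal N)<\mathrm{non}(\mathcal M)<\mathfrak c .$$

**Corollary.** *Assume GCH. An assignment of uncountable regular cardinals to $\mathfrak b$, $\mathfrak d$, $\mathrm{add}(\mathcal M)$, $\mathrm{cov}(\mathcal M)$, $\mathrm{non}(\mathcal M)$, and $\mathrm{cof}(\mathcal M)$ holds in some cofinality-preserving extension if and only if it satisfies (1).*

*Proof.* Only sufficiency needs proof. If the assignment has $\mathrm{cov}(\mathcal M)\le\mathrm{non}(\mathcal M)$, apply the Theorem. Otherwise it has $\mathfrak b\le\mathrm{non}(\mathcal M)\le\mathrm{cov}(\mathcal M)\le\mathfrak d$. Goldstern, Kellner, Mejía, and Shelah [6] showed that, under GCH, any non-decreasing sequence of uncountable regular values can be forced on

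$$\mathrm{add}(\mathcal N),\ \mathrm{cov}(\mathcal N),\ \mathfrak b,\ \mathrm{non}(\mathcal M),\ \mathrm{cov}(\mathcal M),\ \mathfrak d,\ \mathrm{non}(\mathcal N),\ \mathrm{cof}(\mathcal N)$$

without changing cofinalities. ∎

We shall use two standard characterizations, due to Bartoszyński and Miller; see [1, Sections 2.3 and 2.4].

- Call two members of ${}^\omega\omega$ *infinitely equal* if they agree at infinitely many places. Then $\mathrm{non}(\mathcal M)$ is the least size of a family such that every function is infinitely equal to some member. Dually, $\mathrm{cov}(\mathcal M)$ is the least size of a family such that no function is infinitely equal to all members.
- A *slalom* is a sequence of sets $S(n)\subseteq\omega$ with $|S(n)|\le n+1$. It *captures* $y$ if $y(n)\in S(n)$ for all but finitely many $n$. Then $\mathrm{add}(\mathcal N)$ is the least size of a family not captured by one slalom, and $\mathrm{cof}(\mathcal N)$ is the least number of slaloms needed to capture all functions.

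To motivate the construction, suppose that every real has an address in a product of regular cardinals. Suppose also that bounding the address in one factor $\kappa$ always gives a meager set of reals. Then $\mathrm{cov}(\mathcal M)\le\kappa\le\mathrm{non}(\mathcal M)$. We want this for both $\kappa_1$ and $\kappa_4$, and we want similar statements for the other characteristics. Products of cardinals play such a role in [6], and the arrangement of mutually random reals in different directions comes from [4].

We shall get all the directions from one random real. We label its coordinates generically by addresses, and allow each address to see only the coordinates labeled below it. The labeling collapses cardinals. We therefore keep only a generic finite modification of what each address sees, and prove that these modifications conceal the collapse.

## 3. Hidden Parameters

Fix cardinals as in the Theorem, in a ground model $V$. As usual, generic objects are taken in a suitable outer model.

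Let $K=\kappa_1\times\kappa_2\times\kappa_3\times\kappa_4$, ordered coordinatewise by $\le$. We write $\alpha\sqsubseteq\beta$ for the weaker relation that $\alpha_2\le\beta_2$ and $\alpha_3\le\beta_3$.

Choose finite sets $H_j$, numbers $k_j$, and finite sets $L_j$ recursively, in that order, as follows.

- $H_j$ is an initial segment of $\omega$ of even size at least $2^j\prod_{i<j}|L_i|$.
- $2^{k_j}\ge 2^j\prod_{i\le j}|H_i|$.
- $L_j$ consists of the subsets of ${}^{k_j}2$ of size at most $\prod_{i\le j}|H_i|$.

This separation of scales is familiar from creature forcing [5, 8].

Let $R=\prod_jH_j$, with the product $P$ of the uniform probability measures. Let $\Sigma_j=(H_j\times L_j)\cup\{0\}$, where $0$ is a new symbol, thought of as a blank. Give $\Sigma_j$ any abelian group structure with neutral element $0$, and put $\Sigma=\prod_j\Sigma_j$.

A *finite modification* is a map $\varphi:\Sigma\to\Sigma$ such that, for some $n$, the sequence $\varphi(v)\restriction n$ depends only on $v\restriction n$, and $\varphi(v)(j)=v(j)$ for all $j\ge n$. There are countably many finite modifications, and they are closed under composition.

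Our first forcing $\mathbb H$ chooses, by finite partial assignments,

- a label $\lambda(j)\in K$ for each $j\in\omega$,
- a continuous function $\psi_j:R\to L_j$ for each $j\in\omega$, and
- a finite modification $\varphi_\beta$ for each $\beta\in K$.

Write $h=(\lambda,\psi,\varphi)$ for the generic object, and put

$$W=V[h],\qquad W_0=V[\lambda,\varphi].$$

By genericity, every label occurs infinitely often.

For $r\in R$, let $r^{(j)}$ agree with $r$ at those $i>j$ for which $\lambda(i)\sqsubseteq\lambda(j)$, and let it be zero elsewhere. Define $\zeta_j(r)=\psi_j(r^{(j)})$. For $\beta\in K$, define $v_\beta(r)\in\Sigma$ by

$$
v_\beta(r)(j)=\begin{cases}(r_j,\zeta_j(r))&\text{if }\lambda(j)\le\beta,\\ 0&\text{otherwise.}\end{cases}
$$

Two consequences of these definitions will be important:

$$\zeta_j(r)\text{ depends only on the }r_i\text{ with }i>j,\tag{2}$$

$$v_\beta(r)\text{ depends only on the }r_i\text{ with }\lambda(i)\sqsubseteq\beta.\tag{3}$$

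Our second forcing $\mathbb P$, defined in $W$, is a version of Hechler's non-linear iteration [9]. Put $\theta_0=\max\{\theta_1,\kappa_1\}$, so that

$$\theta_1\le\theta_0\le\theta_2\quad\text{and}\quad\kappa_1\le\theta_0\le\kappa_4 .$$

Let $T=\theta_0\times\theta_1\times\theta_2\times\mu$. Call $t=(t_0,t_1,t_2,t_3)\in T$ a *Hechler index* if $t_3=0$, and a *Cohen index* otherwise. Let

$$T_t=\{s\in T: s_i<t_i\text{ for }i=0,1,2\}.$$

Call $I\subseteq T$ *closed* if $T_t\subseteq I$ for all $t\in I$. For example, $\{s:s_i<\xi\}$ is closed for each $i\le2$ and each $\xi$.

The real added at a Hechler index $t$ will be required to dominate only certain functions. A *promise* for $t$ is a function $f:({}^\omega\omega)^{T_t}\to{}^\omega\omega$ of the form

$$
f_{F,\zeta'}(g)(n)=\min\Big\{k:\ P\{r: F(g\restriction J,r,\zeta'(r))(n)>k\}\le2^{-n}\Big\},
$$

where

- $J\subseteq T_t$ belongs to $V$ and is countable there,
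- $F:({}^\omega\omega)^J\times R\times\prod_jL_j\to{}^\omega\omega$ is a Borel function coded in $W_0$, and
- $\zeta'$ is a sequence of continuous functions $\zeta'_j:R\to L_j$, with $\zeta'_j=\zeta_j$ for all but finitely many $j$.

Promises are Borel functions coded in $W$. The only promise for a Cohen index is the zero function.

Given $F$ and $j$, let $F^{[j]}(g,r,z)$ be the pointwise maximum of $F(g,r,z')$ over the finitely many $z'$ that agree with $z$ above $j$. Then

$$f_{F^{[j]},\zeta}\ge f_{F,\zeta'}\quad\text{whenever }\zeta'_i=\zeta_i\text{ for all }i>j.\tag{4}$$

In particular, any finitely many promises for $t$ lie pointwise below a single one.

A condition $p\in\mathbb P$ assigns to finitely many $t\in T$ a *stem* $s^p_t\in{}^{<\omega}\omega$ and a promise $f^p_t$ for $t$. Write $\mathbb P_I$ for the set of conditions with domain included in $I$, and $g_t$ for the union of the stems at $t$ in a generic filter. We put $q\le p$ if every $t\in\operatorname{dom}p$ belongs to $\operatorname{dom}q$ and satisfies the following.

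- $s^q_t\supseteq s^p_t$, and $f^q_t\ge f^p_t$ pointwise.
- The condition $q\restriction T_t$ forces in $\mathbb P_{T_t}$ that $s^q_t(n)\ge f^p_t(\dot g\restriction T_t)(n)$ whenever $|s^p_t|\le n<|s^q_t|$.

This is a definition by recursion on $t_0$, carried out together with the proof of (a) and (b) below.

**Proposition 1.** *Let $G$ be $\mathbb P$-generic over $W$.*

(a) *If $I$ is closed, then $\mathbb P_I$ is a complete suborder of $\mathbb P$.*

(b) *Each $g_t$ belongs to ${}^\omega\omega$, and $f(g\restriction T_t)\le^*g_t$ for every promise $f$ for $t$.*

(c) *If $I$ is closed and $t\notin I$ is a Cohen index, then $g_t$ is Cohen generic over $W[G\cap\mathbb P_I]$.*

(d) *Finitely many conditions whose stems agree at all common indices have a common extension with those same stems.*

*Proof.* If $q\le p\restriction I$ in $\mathbb P_I$, then $q\cup p\restriction(T\setminus I)$ extends both $p$ and $q$. Since restriction to $I$ preserves the order, (a) follows.

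To lengthen a stem at $t$, first extend $p\restriction T_t$ to decide the next value of the promise. Since the promises for $t$ are directed, any given promise can be absorbed into a condition. These two observations give (b), and directedness also gives (d).

For (c), put $I'=I\cup T_t$. Then $I'\cup\{t\}$ is closed, and $\mathbb P_{I'\cup\{t\}}$ is equivalent to the product of $\mathbb P_{I'}$ and Cohen forcing. ∎

We shall repeatedly use the following feature of the definition.

> $(*)$ The forcing $\mathbb P$ depends only on the models $W$ and $W_0$ and on the sequence $\zeta$ up to finitely many changes.

Finally, let $r\in R$ be random over $W[G]$, and set

$$x_\beta=\varphi_\beta(v_\beta(r)),\qquad x=x(h,G,r)=\big(\langle g_t:t\in T\rangle,\langle x_\beta:\beta\in K\rangle\big).$$

The model for the Theorem is $V[x]$. Each individual $v_\beta(r)$ belongs to it, because $v_\beta(r)$ differs only finitely from $x_\beta$. The sequence of all the $v_\beta(r)$ will not belong to it.

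## 4. The Countable Chain Condition

By a *Baire set* we mean a subset of $({}^\omega\omega)^T\times\Sigma^K$ given, in $V$, by a Borel condition on countably many coordinates. Let $\mathbb A$ consist of the Boolean values $[\![\dot x\in B]\!]$, for Baire sets $B$, in the completion of the three-step iteration that adds $h$, $G$, and $r$. It is a countably complete subalgebra.

For a Baire set $B$, write

$$B[h,G]=\{r\in R:x(h,G,r)\in B\}.$$

Thus $B$ has nonzero value if and only if $P(B[h,G])>0$ for some generic pair $(h,G)$.

Two conditions in $\mathbb H$ that use different labels are incompatible, so a Δ-system argument alone will not give the ccc. Once the first few coordinates of $r$ are fixed, however, a change of their labels can be offset by a change of the finite modifications. This lets one generic object imitate another on a chosen basic open set. We shall make one generic object imitate many others, on randomly chosen basic open sets, and then count.

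**Proposition 2.** *The algebra $\mathbb A$ satisfies the countable chain condition.*

*Proof.* Let $B_\iota$, for $\iota<\omega_1$, be Baire sets with nonzero values. By the Lebesgue density theorem, there are conditions $(\eta_\iota,\dot p_\iota)\in\mathbb H*\dot{\mathbb P}$ and finite sequences $u_\iota$ such that

$$(\eta_\iota,\dot p_\iota)\Vdash P\big(B_\iota[\dot h,\dot G]\bigm|[u_\iota]\big)>9/10.\tag{5}$$

Here $[u]$ is the set of extensions of $u$ in $R$.

We may assume that $\eta_\iota$ decides the domain and stems of $\dot p_\iota$. We may also assume that it specifies exactly the following data, for some $N_\iota\ge|u_\iota|$ and some finite $A_\iota\subseteq K$:

- labels $\lambda_\iota(j)$ for $j<N_\iota$,
- functions $\psi_{\iota,j}$ for $j<N_\iota$, each depending only on coordinates below $N_\iota$, and
- modifications $\varphi_{\iota,\beta}$ for $\beta\in A_\iota$.

To arrange the second item, increase $N_\iota$ and use constant functions at the new places.

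Passing to an uncountable subsequence in $V$, we obtain the following.

1. The objects $u_\iota=u$, $N_\iota=N$, and $\psi_{\iota,j}$ are independent of $\iota$. So is the truth value of $\lambda_\iota(i)\sqsubseteq\lambda_\iota(j)$, for all $i,j<N$.
2. The domains of the $\dot p_\iota$ form a Δ-system, and the stems on its root are independent of $\iota$.
3. The $A_\iota$ form a Δ-system with root $A$. For $\beta\in A$ and $j<N$, both $\varphi_{\iota,\beta}$ and the truth value of $\lambda_\iota(j)\le\beta$ are independent of $\iota$.
4. If $\iota<\iota'$, then $\lambda_\iota(j)\le\lambda_{\iota'}(j)$ for all $j<N$.

For item 4 we use, $4N$ times, the fact that an $\omega_1$-sequence of ordinals has a non-decreasing subsequence of length $\omega_1$.

Let $C$ be the set of $w\in\prod_{j<N}H_j$ that extend $u$. By the law of large numbers, fix a positive integer $M$ such that, for uniformly distributed $\vec w=(w_0,\dots,w_{M-1})\in C^M$, the expectation of

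$$\max_{D\subseteq C}\left|\frac{|\{k<M:w_k\in D\}|}{M}-\frac{|D|}{|C|}\right|\tag{6}$$

is less than $1/5$. We shall show that $B_k\cap B_M$ has nonzero value for some $k<M$.

*Changing the labels.* Take a generic $h=(\lambda,\psi,\varphi)$ extending $\eta_M$. For $k<M$, let $\lambda^k$ agree with $\lambda_k$ below $N$ and with $\lambda$ from $N$ on.

Replacing $\lambda$ with $\lambda^k$ does not change any $\zeta_j$. For $j\ge N$ this is because $\zeta_j$ involves only labels at places $\ge j$. For $j<N$ it follows from item 1, since $\psi_j$ reads only coordinates below $N$.

Let $v^k_\beta$ be defined like $v_\beta$, using $\lambda^k$. By item 4, it differs from $v_\beta$ only in being non-blank on

$$D_{k,\beta}=\{j<N:\lambda_k(j)\le\beta\text{ and }\lambda_M(j)\not\le\beta\}.$$

By item 3, this set is empty when $\beta\in A$.

Let $\varepsilon_{k,\beta}$ be the finite modification that puts blanks on $D_{k,\beta}$. For $w\in C$ and $j<N$, the pair $(r_j,\zeta_j(r))$ is constant on $[w]$. Let $\delta_{k,\beta}(w)\in\Sigma$ have these constant values on $D_{k,\beta}$ and be blank elsewhere. The families of all $\varepsilon_{k,\beta}$ and all $\delta_{k,\beta}(w)$ belong to $V$. We have

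$$v_\beta(r)=\varepsilon_{k,\beta}(v^k_\beta(r))\ \text{ for all }r,\qquad v^k_\beta(r)=v_\beta(r)+\delta_{k,\beta}(w)\ \text{ for }r\in[w].\tag{7}$$

*Changing the modifications.* Put $A^*=A_0\cup\dots\cup A_M$. For $\vec w\in C^M$, let $h^{\vec w}=(\lambda,\psi,\varphi^{\vec w})$, where

$$
\varphi^{\vec w}_\beta(v)=\begin{cases}
\varphi_{M,\beta}(v)&\text{if }\beta\in A_M,\\
\varphi_{l,\beta}\big(v+\delta_{l,\beta}(w_l)\big)&\text{if }\beta\in A_l\setminus A\text{ and }l<M,\\
\varphi_\beta\big(v+\sum_{l<M}\delta_{l,\beta}(w_l)\big)&\text{if }\beta\notin A^*.
\end{cases}
$$

For $k<M$, let $h^{k,\vec w}=(\lambda^k,\psi,\varphi^{k,\vec w})$, where

$$
\varphi^{k,\vec w}_\beta(v)=\begin{cases}
\varphi_{k,\beta}(v)&\text{if }\beta\in A_k,\\
\varphi^{\vec w}_\beta\big(\varepsilon_{k,\beta}(v)\big)&\text{if }\beta\in A^*\setminus A_k,\\
\varphi_\beta\big(v+\sum_{l<M,\ l\ne k}\delta_{l,\beta}(w_l)\big)&\text{if }\beta\notin A^*.
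\end{cases}
$$

Then $h^{\vec w}$ extends $\eta_M$, and $h^{k,\vec w}$ extends $\eta_k$. Inspection of the three cases shows that

$$h^{k,\vec w}\text{ does not depend on }w_k.\tag{8}$$

Applying (7) in each case, we also find that

$$\varphi^{k,\vec w}_\beta(v^k_\beta(r))=\varphi^{\vec w}_\beta(v_\beta(r))\quad\text{for all }\beta\in K\text{ and }r\in[w_k].\tag{9}$$

Composition with translation by a finitely supported element of $\Sigma$ permutes the finite modifications. Thus each $h^{\vec w}$ and each $h^{k,\vec w}$ comes from $h$ by coordinatewise permutations, given in $V$, and finitely many changes. All of them are therefore $\mathbb H$-generic over $V$. They give the same $W$, the same $W_0$, and the same $\zeta$. By $(*)$, they give the same $\mathbb P$.

Evaluate $\dot p_M$ at every $h^{\vec w}$, and evaluate $\dot p_k$ at every $h^{k,\vec w}$. By item 2 and Proposition 1(d), these finitely many conditions have a common extension. Let $G$ be $\mathbb P$-generic over $W$ and contain that extension. Now (5) applies to $B_M$ with each pair $(h^{\vec w},G)$, and to $B_k$ with each pair $(h^{k,\vec w},G)$.

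*Counting.* Call $w\in C$ *bad* for a Borel set $X\subseteq R$ if $P(X\mid[w])\le1/2$. If $P(X\mid[u])>9/10$, then fewer than one fifth of the members of $C$ are bad for $X$.

Choose $\vec w\in C^M$ and $k<M$ independently and uniformly. By (8), the probability that $w_k$ is bad for $B_k[h^{k,\vec w},G]$ is less than $1/5$. By the bound on (6), the probability that $w_k$ is bad for $B_M[h^{\vec w},G]$ is less than $2/5$. Fix $\vec w$ and $k$ for which neither happens.

By (9), we have $x(h^{k,\vec w},G,r)=x(h^{\vec w},G,r)$ for all $r\in[w_k]$. Hence both $B_k[h^{\vec w},G]$ and $B_M[h^{\vec w},G]$ occupy more than half of $[w_k]$. Their intersection has positive measure, so $B_k\cap B_M$ has nonzero value. ∎

A countably complete subalgebra with the ccc is a complete subalgebra. The generic filter on $\mathbb A$ and the point $x$ are definable from each other over $V$. Thus $V[x]$ is a ccc extension of $V$, and it has the same cardinals and cofinalities. There are only $\mu^{\aleph_0}=\mu$ Baire sets, so $\mathfrak c\le\mu$ in $V[x]$.

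We can now say precisely what the address of a real is. Let $J\subseteq T$ be a countable set in $V$, and let $\alpha\in K$. Call $(J,\alpha)$ a *support* of a real $y$ if

$$y=F(g\restriction J,v_\alpha(r))\tag{10}$$

for some Borel function $F$ coded in $W_0$. When $y$ is a slalom or a code for a null set, we take all values of $F$ to be objects of the same sort. With $F$ fixed, we also regard (10) as defining a Borel function $y(r)$ of a variable $r\in R$.

**Lemma.** *Every real in $V[x]$ has a support, and a support remains one when $\alpha$ is increased. Suppose $\kappa$ is uncountable and regular in $V$, and $Y\in V[x]$ is a set of reals of size less than $\kappa$ there. Then some set in $V$ of fewer than $\kappa$ pairs contains a support of every member of $Y$.*

*Proof.* An $\mathbb A$-name for a real is determined by countably many Baire sets. It is therefore given by a Borel function, coded in $V$, of $g\restriction J$ and $\langle x_\beta:\beta\in E\rangle$, for some countable $J$ and $E$. Let $\alpha$ be an upper bound for $E$.

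For $\beta\le\alpha$, we get $v_\beta(r)$ from $v_\alpha(r)$ by putting blanks wherever $\lambda(j)\not\le\beta$. We then get $x_\beta$ by applying $\varphi_\beta$. These operations are continuous, and their sequence is coded in $W_0$. This proves the first sentence.

For the rest, apply the same argument in $V$ to each term of a name for an enumeration of $Y$. ∎

From now on, all cardinalities and characteristics are computed in $V[x]$. Borel assertions about its reals may be checked in the larger model $W[G][r]$.

## 5. Baire Category

We begin with domination.

**Proposition 3.** $\mathfrak b=\theta_1$ *and* $\mathfrak d=\theta_2$.

*Proof.* Let $y\in{}^\omega\omega$ have support $(J,\alpha)$. Define $\bar y\in W[g\restriction J]$ by

$$\bar y(n)=\min\{k:P\{r:y(r)(n)>k\}\le2^{-n}\}.$$

The Borel–Cantelli lemma gives $y\le^*\bar y$.

If $t$ is a Hechler index and $J\subseteq T_t$, then $\bar y$ is the value of a promise for $t$. So $y\le^*g_t$. There are $\theta_2$ Hechler indices, and every ground model subset of $T$ of size less than $\theta_1$ is included in $T_t$ for one of them. Hence $\mathfrak d\le\theta_2$ and $\mathfrak b\ge\theta_1$.

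Now let $i\in\{1,2\}$, and for each $\xi<\theta_i$ fix a Cohen index $t^\xi$ with $t^\xi_i=\xi$. If $J\subseteq\{s:s_i<\xi\}$, then Proposition 1(c) gives $g_{t^\xi}\not\le^*\bar y$, and so $g_{t^\xi}\not\le^*y$. For $i=1$, this shows that these $\theta_1$ reals form an unbounded family. For $i=2$, it shows, by the Lemma, that no family of fewer than $\theta_2$ reals is dominating. ∎

In the first half of the next proof, a Cohen real is read as a sequence of continuous functions and evaluated at a random point. Pawlikowski [11] used this kind of device to obtain Cohen reals over random extensions.

**Proposition 4.** $\mathrm{cov}(\mathcal M)=\kappa_1$ *and* $\mathrm{non}(\mathcal M)=\kappa_4$.

*Proof.* In $V$, list the continuous functions $\Sigma\to\omega$ as $e_0,e_1,\dots$. For $\xi<\theta_0$ and $v\in\Sigma$, put

$$c_{\xi,v}(n)=e_{g_t(n)}(v),\qquad\text{where }t=(\xi,0,0,1).$$

Suppose $y\in{}^\omega\omega$ has support $(J,\alpha)$, with $J\subseteq I=\{s:s_0<\xi\}$. A Borel function $\Sigma\to\omega$ agrees with a continuous one outside a set of arbitrarily small measure, with respect to the distribution of $v_\alpha(r)$. So $W[G\cap\mathbb P_I]$ contains an $a\in{}^\omega\omega$ such that

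$$P\{r:y(r)(n)\ne e_{a(n)}(v_\alpha(r))\}\le2^{-n}\quad\text{for all }n.$$

At our random $r$, we have $y(n)=e_{a(n)}(v_\alpha(r))$ for all but finitely many $n$. By Proposition 1(c), $g_t$ and $a$ are infinitely equal. Therefore $y$ and $c_{\xi,v_\alpha(r)}$ are infinitely equal.

Given fewer than $\kappa_1$ reals, the Lemma lets us use the same $\xi$ and $\alpha$ for all of them. Since $c_{\xi,v_\alpha(r)}\in V[x]$, we get $\mathrm{cov}(\mathcal M)\ge\kappa_1$.

Also, $V[x]$ contains the family of all $c_{\xi,v}$ such that $v$ differs finitely from some $x_\alpha$. This family has size at most $\theta_0\cdot|K|=\kappa_4$. Hence $\mathrm{non}(\mathcal M)\le\kappa_4$.

For the reverse inequalities, consider the meager sets

$$M_\beta=\{y\in{}^\omega\omega: y(j)\ne r_j\text{ for all but finitely many }j\text{ with }\lambda(j)=\beta\}.$$

We claim that $y\in M_\beta$ whenever $y$ has a support $(J,\alpha)$ with $\beta\not\le\alpha$.

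Suppose $\lambda(j)=\beta$. Fix all coordinates of a variable point $r\in R$ except $r_j$. The entry $v_\alpha(r)(j)$ is blank. By (2), the only parts of $v_\alpha(r)$ that can vary with $r_j$ are the $\zeta_i(r)$ for $i<j$. So $y(r)(j)$ takes at most $\prod_{i<j}|L_i|$ values. It follows that

$$P\{r:y(r)(j)=r_j\}\le\frac{\prod_{i<j}|L_i|}{|H_j|}\le2^{-j},$$

and the Borel–Cantelli lemma proves the claim.

For $1\le i\le4$ and $\xi<\kappa_i$, let $\beta(i,\xi)\in K$ have $\xi$ in coordinate $i$ and zero in the others. The places labeled $\beta(i,\xi+1)$ are exactly those where $v_{\beta(i,\xi)}(r)$ is blank and $v_{\beta(i,\xi+1)}(r)$ is not. Consequently,

$$x\text{ determines }r\restriction\lambda^{-1}\{\beta(i,\xi+1)\}\text{ up to finite changes, uniformly in }i\text{ and }\xi.\tag{11}$$

Thus $V[x]$ contains a sequence of codes for the sets $M_{\beta(i,\xi+1)}$. By the claim and the Lemma, every set of fewer than $\kappa_i$ reals of $V[x]$ is included in $M_{\beta(i,\xi+1)}$ for some $\xi<\kappa_i$. Taking $i=1$ gives $\mathrm{cov}(\mathcal M)\le\kappa_1$. Taking $i=4$ gives $\mathrm{non}(\mathcal M)\ge\kappa_4$. ∎

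## 6. Measure

In the second and third coordinates of $K$, (3) gives exact independence. This supplies random reals.

**Proposition 5.** $\mathrm{non}(\mathcal N)\le\kappa_2$ *and* $\mathrm{cov}(\mathcal N)\ge\kappa_3$.

*Proof.* Let $\rho_\beta\in{}^\omega2$ list the parities of the $r_j$ with $\lambda(j)=\beta$, in increasing order of $j$. As a function of $r$, it has the usual uniform distribution.

Suppose a code for a null $G_\delta$ set has support $(J,\alpha)$, and $\beta\not\sqsubseteq\alpha$. By (3), this code and $\rho_\beta$ depend on disjoint sets of coordinates of $r$. Fubini's theorem shows that $\rho_\beta$ is outside the null set.

By (11), $V[x]$ contains the set of all reals that share a tail with some $\rho_{\beta(2,\xi+1)}$. This set has size at most $\kappa_2$, and it is not null. Similarly, by the Lemma, any family of fewer than $\kappa_3$ null sets omits some $\rho_{\beta(3,\xi+1)}$. ∎

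The functions $\psi_j$ have so far been only an obstacle. Their purpose is to prove the reverse inequalities. This is also where we need the restriction that the function $F$ in a promise be coded in $W_0$. That restriction allows us to choose one $\psi_j$ after seeing $G$.

**Proposition 6.** $\mathrm{non}(\mathcal N)\ge\kappa_2$ *and* $\mathrm{cov}(\mathcal N)\le\kappa_3$.

*Proof.* Let $N_\beta$ be the set of $y\in{}^\omega2$ such that, for infinitely many $j$, the entry $x_\beta(j)$ is a pair whose second component contains $y\restriction k_j$. Every member of $L_j$ has relative size at most $2^{-j}$ in ${}^{k_j}2$. So $N_\beta$ is null.

We claim that $y\in N_\beta$ whenever $y$ has a support $(J,\alpha)$ with $\alpha\sqsubseteq\beta$ and $\beta\not\le\alpha$.

The claim suffices. Indeed, by the Lemma, any fewer than $\kappa_2$ reals then lie in a single $N_\beta$ with $\beta\in\{0\}\times\kappa_2\times\kappa_3\times\{0\}$, and there are $\kappa_3$ such $\beta$.

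To prove the claim, work over $W_0$, and fix $J$, $\alpha$, $\beta$, and the function $F$ in (10). For $j_0\in\omega$, let

$$X[\psi,G]=\{r: y(r)\restriction k_j\notin\zeta_j(r)\text{ for all }j\ge j_0\text{ with }\lambda(j)=\beta\}.$$

It is enough to show that this set is forced to be null. Suppose instead that $(\sigma,\dot p)$ forces its measure to exceed some rational $\delta>0$. Here $\sigma$ is a condition for adding $\psi$, and $\dot p$ names a member of $\mathbb P$.

Extend $\sigma$ so that it specifies exactly $\psi\restriction m$, for some $m\ge j_0$, and has the following properties.

- It decides the domain and stems of $\dot p$.
- For each Hechler index $t$ in that domain, it decides a function $F_t$, coded in $W_0$, and forces that the promise at $t$ is $f_{F_t,\zeta'}$ for some $\zeta'$ agreeing with $\zeta$ from $m$ on.

Choose $j\ge m$ with $\lambda(j)=\beta$, and take a generic $\psi$ extending $\sigma$. Let $p^+\in\mathbb P$ have the same domain and stems as $\dot p$, with the promises $f_{F_t^{[j]},\zeta}$ at its Hechler indices. Take $G$ generic over $W$ with $p^+\in G$.

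Now let $\psi'$ result from replacing $\psi_j$ with any continuous $\chi:R\to L_j$. Then $\psi'$ is generic over $W_0$, extends $\sigma$, and generates $W$. By $(*)$, it gives the same $\mathbb P$. By (4), the condition $p^+$ extends the value of $\dot p$ at $\psi'$. Thus $(\psi',G)$ is a generic pair containing $(\sigma,\dot p)$, and so

$$P(X[\psi',G])>\delta\quad\text{for every choice of }\chi.\tag{12}$$

Since $\lambda(j)\not\le\alpha$, the function $y(r)$ is unaffected by the choice of $\chi$. Define

$$\chi^*(r)=\{y(r')\restriction k_j:\ r'\in R\text{ agrees with }r\text{ above }j\}.$$

This is a Borel function into $L_j$, and $y(r)\restriction k_j\in\chi^*(r)$ for every $r$. By (3) and $\alpha\sqsubseteq\beta$, it depends only on the $r_i$ with $i>j$ and $\lambda(i)\sqsubseteq\lambda(j)$.

Choose a continuous $\chi$ that depends only on these coordinates and agrees with $\chi^*$ outside a set of measure less than $\delta$. Since $\chi(r^{(j)})=\chi(r)$, the function $\zeta_j$ computed from $\psi'$ is $\chi$ itself. Therefore $X[\psi',G]\subseteq\{r:\chi(r)\ne\chi^*(r)\}$. This contradicts (12). ∎

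The remaining values follow from a symmetry of $\mathbb P$.

**Proposition 7.** $\mathrm{add}(\mathcal N)=\aleph_1$ *and* $\mathrm{cof}(\mathcal N)=\mathfrak c=\mu$.

*Proof.* Let $T^0$ be the set of the $\mu$ Cohen indices of the form $(0,0,0,\gamma)$. Since $\mathfrak c\le\mu$, it suffices to show that each slalom in $V[x]$ captures $g_t$ for only countably many $t\in T^0$.

Let the slalom $S$ have support $(J,\alpha)$, and let $t\in T^0\setminus J$. Put

$$\bar S(n)=\{k:P\{r:k\in S(r)(n)\}>2^{-n}\}.$$

Then $|\bar S(n)|\le(n+1)2^n$, and $\bar S$ is a Borel function of $g\restriction J$, coded in $W$. We claim that $g_t(n)\notin\bar S(n)$ for infinitely many $n$. The Borel–Cantelli lemma, applied along those $n$, then shows that $S$ does not capture $g_t$.

Suppose that some $p\in\mathbb P$ forces $g_t(n)\in\bar S(n)$ for all $n\ge n_0$. We may assume $t\in\operatorname{dom}p$. Fix $n\ge\max\{n_0,|s^p_t|\}$, and choose distinct indices $t^i\in T^0\setminus(J\cup\operatorname{dom}p)$ for $0\le i\le(n+1)2^n$.

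Interchanging $t$ and $t^i$ induces an automorphism of $\mathbb P$ that fixes $\bar S$. The image $p^i$ of $p$ forces $g_{t^i}(n)\in\bar S(n)$. By Proposition 1(d), the $p^i$ have a common extension with the same stems. Since the $t^i$ are Cohen indices, we can extend further to make $g_{t^i}(n)=i$ for every $i$. This contradicts the bound on $|\bar S(n)|$. ∎

Propositions 3–7 hold for every choice of the generic objects, so $\mathbb A$ forces their conclusions. Together with Proposition 2, this proves the Theorem.

## 7. Additivity of Measure

The Corollary finishes the problem of regular values for the six cardinals in (1). It does not finish the corresponding problem for all of Cichoń's diagram. Our models always have $\mathrm{non}(\mathcal N)\le\mathrm{cov}(\mathcal N)$, and they leave $\mathrm{add}(\mathcal N)$ and $\mathrm{cof}(\mathcal N)$ at their extreme values.

The natural way to move these last two cardinals is to let $\mathbb P$ add slaloms as well as dominating reals. A slalom capturing the functions $a$ from the proof of Proposition 4 can be evaluated at $v_\alpha(r)$, and the result captures the corresponding reals $y$.

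The difficulty lies in Proposition 2. Its proof combines a number of conditions that grows with $N$. Hechler conditions with a common stem can be combined in any finite number, but a slalom stem has room for only boundedly many promises. Lengthening the stem makes more room, but it may require deciding more labels and hence increasing $N$.

We do not know whether the resulting algebra is ccc. In particular, we leave open whether all ten values in Cichoń's diagram can be different while $\mathrm{cov}(\mathcal M)<\mathrm{non}(\mathcal M)$.

## References

1. T. Bartoszyński and H. Judah, *Set Theory: On the Structure of the Real Line*, A K Peters, 1995.
2. T. Bartoszyński, H. Judah, and S. Shelah, *The Cichoń diagram*, J. Symbolic Logic 58 (1993).
3. A. Blass, *Reductions between cardinal characteristics of the continuum*, Contemp. Math. 192 (1996); arXiv:math/9407203.
4. J. Brendle, *Shattered iterations*, preprint, 2023.
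5. A. Fischer, M. Goldstern, J. Kellner, and S. Shelah, *Creature forcing and five cardinal characteristics in Cichoń's diagram*, Arch. Math. Logic 56 (2017).
6. M. Goldstern, J. Kellner, D. A. Mejía, and S. Shelah, *Cichoń's maximum without large cardinals*, J. Eur. Math. Soc. 24 (2022), 3951–3967.
7. M. Goldstern, J. Kellner, and S. Shelah, *Cichoń's maximum*, Ann. of Math. (2) 190 (2019), 113–143.
8. M. Goldstern and S. Shelah, *Many simple cardinal invariants*, Arch. Math. Logic 32 (1993).
9. S. H. Hechler, *On the existence of certain cofinal subsets of ${}^\omega\omega$*, Proc. Sympos. Pure Math. 13, Part II, Amer. Math. Soc., 1974.
10. J. Kellner, S. Shelah, and A. Tănasie, *Another ordering of the ten cardinal characteristics in Cichoń's diagram*, Comment. Math. Univ. Carolin. 60 (2019).
11. J. Pawlikowski, *Why Solovay real produces Cohen real*, J. Symbolic Logic 51 (1986).
12. J. Pawlikowski and I. Recław, *Parametrized Cichoń's diagram and small sets*, Fund. Math. 147 (1995).
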